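# Quasistationary Distributions and Sharp Relaxation for Exponentially Ergodic Particle Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quasistationary distributions (QSDs) of every translation invariant, finite range particle system on $\mathbb Z^d$ which converges exponentially fast to the empty configuration and is irreducible modulo translations. There is exactly one. We identify its domain of attraction and obtain survival asymptotics which are uniform in the initial configuration. No monotonicity, additivity, duality or small parameter is needed, and for attractive spin systems the exponential convergence holds in the whole subcritical phase. The proof rests on a spectral estimate which also applies when there is no absorbing state. For the stochastic Ising model, in every dimension and at every temperature above the critical one, it shows that the magnetization decays like a constant times $e^{-\gamma t}$ and the equilibrium autocorrelation like a constant times $t^{-d/2}e^{-\gamma t}$.

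## 1. Introduction

### 1.1 Assumptions and Definitions

Fix $d\ge1$ and a finite set $W\ni0$ with at least two elements, and let $\Omega=W^{\mathbb Z^d}$. Write $|x|$ for the sup norm on $\mathbb Z^d$, $B(x,\ell)$ for the closed ball, and $B_\ell=B(0,\ell)$. Sites are ordered lexicographically. Put $(\theta_x\eta)(y)=\eta(x+y)$, and let $\eta^{x,k}$ be $\eta$ with the spin at $x$ replaced by $k$.

A *particle system* is given by a range $r\ge1$, finitely many maps $m_j:\Omega\to\Omega$ which read and rewrite only the spins in $B_r$, and rates $q_j>0$. For each $z$ and $j$, the translate of $m_j$ to $B(z,r)$ is applied at the times of an independent Poisson process of rate $q_j$. We call this an *update centered at $z$*. Every translation invariant, finite range system in continuous time has this form.

The updates define a random flow $X_t:\Omega\to\Omega$. We write $\eta_t=X_t\eta$, with law $P_\eta$, expectation $E_\eta$ and semigroup $P_t$. Positive constants $c,C,\epsilon$ may change from line to line.

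Our basic hypothesis is exponential ergodicity.

**HP-1.** $|P_\eta(\eta_t(0)=k)-P_{\eta'}(\eta_t(0)=k)|\le Ce^{-\epsilon t}$ for all $\eta,\eta'\in\Omega$, $k\in W$ and $t\ge0$.

A site is *occupied* if its spin is not $0$. Let $N(\eta)$ be the number of occupied sites, $\operatorname{diam}\eta$ the diameter of the set they form, and $\mathbf 0$ the empty configuration. Let $S$ be the countable set of configurations with $0<N<\infty$, taken modulo translations.

**HP-2.** Every $m_j$ fixes $\mathbf 0$, and the Markov chain induced on $S\cup\{\mathbf 0\}$ is irreducible on $S$.

Under HP-2, let $\tau$ be the hitting time of $\mathbf 0$. Functions on $S$ are extended by $0$ at $\mathbf 0$.

**Definition 1.** A probability measure $\nu$ on $S$ is a QSD with absorption parameter $\lambda$ if $\nu P_t=e^{-\lambda t}\nu$ on $S$ for all $t$. Its *domain of attraction* consists of the laws $\mu$ on $S$ with $P_\mu(\eta_t\in\cdot\mid\tau>t)\to\nu$. The critical parameter is $\lambda_{cr}=\sup\{\lambda:E_\eta e^{\lambda\tau}<\infty\}$.

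Ben-Ari and Jiang [4] represent the QSDs of a general irreducible chain according to whether the moment generating function (MGF) of $\tau$ is finite or infinite at the absorption parameter. They show that there is a continuum of QSDs if the MGF at some $\lambda<\lambda_{cr}$ tends to infinity with the initial state, and none with parameter $\lambda$ if it is bounded. They also note that some chains satisfy neither condition. Particle systems are typical of this gap: the MGF is large when there are many particles, but stays bounded when two particles are moved apart. Our first aim is to settle existence, uniqueness and attraction for this class.

Our method also applies to systems which never die out. A *spin system* has $W=\{0,1\}$, and the spin at $z$ flips up at rate $c_+(\theta_z\eta)$ and down at rate $c_-(\theta_z\eta)$, where $c_\pm$ depend only on the spins in $B_r\setminus\{0\}$. It is *attractive* if $c_+$ is nondecreasing and $c_-$ is nonincreasing.

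We always realize an attractive spin system as follows. Fix $q>\max c_++\max c_-$, and let $\psi=c_+/q$ on $\{\eta(0)=0\}$ and $\psi=1-c_-/q$ on $\{\eta(0)=1\}$. At rate $q$, the site $z$ draws a uniform variable $U$ and takes the value $1_{\{U<\psi(\theta_z\eta)\}}$. This uses finitely many maps, all order preserving.

**HP-3.** The system is an attractive spin system and $c_\pm>0$.

Under HP-3 the two maps "set the spin to $0$" and "set the spin to $1$" have positive rates.

### 1.2 Preliminary Results

A *chain* is a sequence of updates with increasing times whose consecutive centers are within distance $2r$. Let $R_t(x)$ be $2r$ times the largest length of a chain in $[0,t]$ whose first or last center lies in $B(x,r)$. Let $X^\Lambda_t$ be the flow which uses only the updates centered in $\Lambda$.

**Lemma 1.1.** There is $v>0$ with $Ee^{R_t(x)}\le2e^{vt}$. Moreover:

1. If $\eta,\eta'$ agree on $B(x,R_t(x))$, and so do $\Lambda,\Lambda'$, then $X_t^\Lambda\eta(x)=X_t^{\Lambda'}\eta'(x)$.
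2. If $\eta,\eta'$ differ only at $x$, then $X_t^\Lambda\eta$ and $X_t^\Lambda\eta'$ agree off $B(x,R_t(x))$.

*Proof.* Information travels only along chains, which gives both items. Let $b=(4r+1)^d\sum_jq_j$. The expected number of chains of length $n$ which begin or end in $B(x,r)$ is at most $2(bt)^n/n!$. Multiply by $e^{2rn}$, sum, and take $v=be^{2r}$. ∎

The *damage* of a pair $\eta,\eta'$ at time $t$ is the set $D=\{z:X_t\eta(z)\ne X_t\eta'(z)\}$. Let $a(t)$ be the supremum of $E|D|$ over pairs differing at one site, and let
$$\delta(t)=\sup_{\eta,\eta'\in\Omega}P\big(X_t\eta(0)\ne X_t\eta'(0)\big).$$
The next lemma combines path coupling [5] with an idea of Holley [13].

**Lemma 1.2.** The limit $\gamma=-\lim t^{-1}\log a(t)$ exists, $\gamma\le v$, and $\delta(t)=e^{-\gamma t+o(t)}$. If HP-1 holds together with HP-2 or HP-3, then $\gamma>0$.

*Proof.* Changing one spin at a time shows that a pair differing at $n$ sites has $E|D|\le na(t)$. Hence $a(t+s)\le a(t)a(s)$. The function $a$ is locally bounded by Lemma 1.1. A given site is covered by no update with probability at least $e^{-vt}$, so $a(t)\ge e^{-vt}$. Thus $\gamma$ exists and $\gamma\le v$.

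With $\ell=8vt$, Lemma 1.1 gives
$$a(t)\le|B_\ell|\,\delta(t)+Ce^{-3vt},\qquad\delta(t)\le|B_\ell|\,a(t)+Ce^{-3vt},$$
which proves the claim on $\delta$. Finally, $\delta(t)\le2\sup_\eta P_\eta(\eta_t(0)\ne0)$ under HP-2, and $\delta(t)=E_{\mathbf 1}\eta_t(0)-E_{\mathbf 0}\eta_t(0)$ under HP-3. ∎

**Lemma 1.3.** For every $t>0$ there are $\alpha\in(0,\frac14]$ and $\ell_0$ with the following property. Let $D$ and $D'$ be the damages of two pairs, differing only at $x$ and only at $x'$ respectively. Put
$$Y=\sum_{z\in D}e^{\alpha|z-x|},\qquad Y'=\sum_{z\in D'}e^{\alpha|z-x'|}.$$
Then $EY^2$ is bounded uniformly in the pair, and $E[YY']\le2a(t)^2$ whenever $|x-x'|\ge\ell_0$.

*Proof.* With $R=R_t(x)$ we have $Y\le|B_R|e^{R/4}\in L^2$ and $0\le Y-|D|\le|B_R|(e^{\alpha R}-1)$. So $Y\to|D|$ in $L^2$ as $\alpha\to0$, uniformly in the pair.

Let $\tilde D$ be the damage under $X_t^{B(x,2\ell)}$. Then $|\tilde D|\le|B_R|$, and $\tilde D=D$ if $R_t(z)\le\ell$ for all $z\in B(x,\ell)$. So $|\tilde D|\to|D|$ in $L^2$ as $\ell\to\infty$, again uniformly. If $|x-x'|>4\ell$, then $\tilde D$ and $\tilde D'$ are independent. Since $E|D|$ and $E|D'|$ are at most $a(t)$, and $a(t)>0$, the claim follows. ∎

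## 2. Results

- Section 2.1 describes the QSDs of absorbed systems. The proofs are in Section 4.
- Section 2.2 treats systems with positive rates. The proofs are in Section 5.
- Section 2.3 states the spectral estimate behind both. It is proved in Section 3.

Throughout, $\gamma$ is the constant of Lemma 1.2.

### 2.1 Absorbed Systems

**Theorem 2.1.** Assume HP-1 and HP-2.

1. There is exactly one QSD $\nu$. Its absorption parameter is $\lambda_{cr}=\gamma$, and $\nu(e^{\epsilon\operatorname{diam}})<\infty$.
2. There is a function $h$ on $S$ with $P_th=e^{-\gamma t}h$, $\nu(h)=1$ and $cN\le h\le CN$.
3. There is $K>0$ such that for all $\eta\in S$, $t\ge0$ and $A\subset\{\zeta\in S:\operatorname{diam}\zeta\le Kt\}$, with $M=e^{-\gamma t}h(\eta)$,
$$\big|P_\eta(\tau>t)-(1-e^{-M})\big|+\big|P_\eta(\eta_t\in A)-\nu(A)Me^{-M}\big|\le Ce^{-\epsilon t}(M\wedge1).\tag{2.1}$$
4. A law $\mu$ on $S$ is in the domain of attraction of $\nu$ if and only if
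$$\lim_{n\to\infty}\frac{\mu\big((N\wedge n)^2\big)}{n\,\mu(N\wedge n)}=0.\tag{2.2}$$
In particular this holds when $\mu(N)<\infty$.

**Corollary 2.2.** Assume HP-1 and HP-2. For each $\eta\in S$, $e^{\gamma t}P_\eta(\tau>t)\to h(\eta)$ and $P_\eta(\eta_t\in\cdot\mid\tau>t)\to\nu$ in total variation, both exponentially fast. As $N(\eta)\to\infty$, whatever the shape of $\eta$,
$$P_\eta\big(\gamma\tau-\log h(\eta)\le s\big)\to\exp(-e^{-s}).$$

For attractive systems, HP-1 holds throughout the interior of the ergodic phase.

**Proposition 2.3.** Consider an attractive spin system with $c_+(\mathbf 0)=0$ and $P_{\mathbf 1}(\eta_t(0)=1)\to0$. For every $u>0$, the system with rates $c_+$ and $c_-+u$ satisfies HP-1.

We compare these statements with earlier work.

1. In the terminology of [4], $\lambda_{cr}$ is in the infinite MGF regime, and for $\lambda<\lambda_{cr}$ no point of the Martin entrance boundary is a QSD.
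2. Ferrari, Kesten and Martínez [9] proved $R$-positivity and a Yaglom limit for a class of discrete time automata containing subcritical oriented percolation. For the subcritical contact process the corresponding results are due to Sturm and Swart [20] and to Andjel, Ezanno, Groisman and Rolla [1]. For that process, uniqueness of the QSD is due to Arrejoría, Groisman and Rolla [3], and a Poisson limit for the surviving clusters to Deshayes and Rolla [7]. The contact process is additive, so its state is a union of clusters grown from single particles. Theorem 2.1 needs no such structure.
3. Condition (2.2) resembles the conditions of Rubin and Vere-Jones [19] for branching processes. There, heavier tails can lead to other QSDs. Here they lead to loss of mass.
4. HP-1 is necessary for parts 2 and 3. They give $P_\eta(\tau>t)\le CN(\eta)e^{-\gamma t}$, and with Lemma 1.1 such a bound implies HP-1.
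5. Proposition 2.3 is a continuous time form of a theorem of Hartarsky [10], which uses the method of [8, 18].

### 2.2 Attractive Systems with Positive Rates

Under HP-1 and HP-3 there is a unique invariant law $\varpi$. Define
$$\Gamma(t,x)=\operatorname{Cov}_\varpi\big(\eta_0(0),\eta_t(x)\big),\qquad\hat\Gamma(t,p)=\sum_xe^{ip\cdot x}\,\Gamma(t,x),\quad p\in[-\pi,\pi]^d.$$

**Theorem 2.4.** Assume HP-1 and HP-3.

1. There is $A_0>0$ such that
$$E_{\mathbf 1}\eta_t(0)-E_{\mathbf 0}\eta_t(0)=A_0e^{-\gamma t}\big(1+O(e^{-\epsilon t})\big).$$
2. Suppose also that $\varpi$ is reversible and that $c_+(\mathbf 0^{e_j,1})>c_+(\mathbf 0)$ for each coordinate vector $e_j$. Then there are a neighborhood $\mathcal U$ of $0$ and real analytic functions $\gamma(p)$ and $Z(p)>0$ on $\mathcal U$ such that, uniformly in $p$,
$$\hat\Gamma(t,p)=\begin{cases}e^{-\gamma(p)t}\big(Z(p)+O(e^{-\epsilon t})\big)&p\in\mathcal U,\\ O(e^{-(\gamma+\epsilon)t})&p\notin\mathcal U.\end{cases}$$
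Here $\gamma(p)=\gamma+\frac12p\cdot\Sigma p+O(|p|^4)$ with $\Sigma$ positive definite. Consequently, uniformly in $x$,
$$\Gamma(t,x)=\frac{Z(0)e^{-\gamma t}}{\sqrt{(2\pi t)^d\det\Sigma}}\Big(e^{-x\cdot\Sigma^{-1}x/(2t)}+o(1)\Big).\tag{2.3}$$

In part 2, $\gamma$ is the spectral gap in $L^2(\varpi)$. Indeed, local functions relax at least at rate $\gamma$ by Lemma 1.2, and (2.3) shows that this rate is attained.

Part 2 describes an isolated one-particle band at the bottom of the spectrum seen by the spin. For the stochastic Ising model, such a band was constructed at sufficiently high temperature by Minlos [17]. To our knowledge neither part was known up to the critical temperature when $d\ge2$. The static counterpart of (2.3) is the Ornstein–Zernike theorem of Campanino, Ioffe and Velenik [6].

### 2.3 The Damage Operator

Let $\mathcal E=\{(\eta,k)\in\Omega\times W:k\ne\eta(0)\}$. For $g:\mathcal E\to\mathbb C$ and $y\ne0$, let $\operatorname{osc}_yg$ be the supremum of $|g(\eta,k)-g(\eta',k)|$ over $\eta,\eta'$ differing only at $y$. Put
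$$w(y)=(1+|y|)^{d+1},\qquad[g]=\sup_{y\ne0}w(y)\operatorname{osc}_yg,\qquad\|g\|=\|g\|_\infty+[g].$$
Let $\mathcal B$ be the Banach space of continuous $g$ with $\|g\|<\infty$.

Given $(\eta,k)\in\mathcal E$, let $D$ be the damage of $\eta,\eta^{0,k}$ at time $t$. Let $\zeta^x$ equal $X_t\eta^{0,k}$ at the sites smaller than $x$ and $X_t\eta$ at all other sites. For $\varphi:\mathbb Z^d\to\mathbb C$, define
$$\mathcal L_t^\varphi g(\eta,k)=E\sum_{x\in D}\varphi(x)\,g\big(\theta_x\zeta^x,\;X_t\eta^{0,k}(x)\big).\tag{2.4}$$
The sum resolves the damage into single spin changes and evaluates $g$ at each of them. We write $\mathcal L_{t,p}$ when $\varphi(x)=e^{ip\cdot x}$.

**Theorem 2.5.** Consider any particle system. Let $t>0$, let $\alpha$ be as in Lemma 1.3, and put $\kappa_t=2^{d+2}a(t)^2$. There is $C_t$ such that, whenever $|\varphi(x)|\le e^{\alpha|x|}$ for all $x$, the operator $\mathcal L^\varphi_t$ maps $\mathcal B$ to itself and
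$$\|\mathcal L_t^\varphi g\|_\infty\le C_t\|g\|_\infty,\qquad[\mathcal L_t^\varphi g]\le\kappa_t[g]+C_t\|g\|_\infty.\tag{2.5}$$
On $\mathcal B$, or on any closed invariant subspace, its spectrum outside any centered disc of radius larger than $\kappa_t$ consists of finitely many eigenvalues of finite algebraic multiplicity.

The important feature is the square in $\kappa_t$. When $\gamma>0$ we can, and do, fix $T$ such that
$$\kappa:=\kappa_T<\rho:=e^{-\gamma T}.\tag{2.6}$$
The guiding idea is that of the Hunziker–van Winter–Zhislin theorem in quantum mechanics: once translations are factored out, essential spectrum requires two distant excitations. Estimate (2.5) expresses this as a Doeblin–Fortet inequality.

## 3. Proof of the Result of Section 2.3

Write $\mathcal L=\mathcal L^\varphi_t$ and $R=R_t(0)$. The sum in (2.4) is bounded by $\|g\|_\infty|B_R|e^{\alpha R}$, which gives the first inequality in (2.5). Almost surely every coordinate of $X_t\eta$ depends on finitely many spins of $\eta$. So $\mathcal Lg$ is continuous by dominated convergence.

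For $|y|<\ell_0$ we have $w(y)\operatorname{osc}_y\mathcal Lg\le C_t\|g\|_\infty$. Now let $|y|\ge\ell_0$, and let $\eta,\eta'$ differ only at $y$. Consider the event
$$G=\{R_t(0)\le|y|/4,\ R_t(y)\le|y|/4\}.$$
On $G$, Lemma 1.1 gives
$$X_t\eta=X_t\eta',\quad X_t\eta^{0,k}=X_t\eta'^{\,0,k}\qquad\text{off }B(y,|y|/4),$$
$$X_t\eta=X_t\eta^{0,k},\quad X_t\eta'=X_t\eta'^{\,0,k}\qquad\text{off }B(0,|y|/4).$$
The two balls are at distance at least $|y|/2$. Hence the sums (2.4) for $\eta$ and $\eta'$ run over the same set $D\subset B(0,|y|/4)$, with the same second arguments. The two versions of $\zeta^x$ differ exactly on the damage $D'\subset B(y,|y|/4)$ of the pair $\eta,\eta'$. On $G$, the sums therefore differ by at most
$$\sum_{x\in D}\sum_{z\in D'}e^{\alpha|x|}\operatorname{osc}_{z-x}g\le\frac{2^{d+1}[g]}{w(y)}\,YY'.$$
By Lemma 1.3 the expectation of the right side is at most $\kappa_t[g]/w(y)$.

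We have $P(G^c)\le4e^{vt-|y|/4}$. By Cauchy–Schwarz, $G^c$ contributes at most $C_t\|g\|_\infty e^{-|y|/8}$. This proves (2.5).

Iterating (2.5) gives $\|\mathcal L^ng\|\le\kappa_t^n\|g\|+C_{t,n}\|g\|_\infty$. If $\eta,\eta'$ agree on $B_\ell$, continuity and telescoping give
$$|g(\eta,k)-g(\eta',k)|\le[g]\sum_{|y|>\ell}w(y)^{-1}.$$
So the unit ball of $\mathcal B$ is totally bounded for $\|\cdot\|_\infty$.

Hennion's theorem [11] states the following. If the unit ball of a Banach space is totally bounded for a weaker norm $|\cdot|$, and $\|\mathcal L^ng\|\le\kappa^n\|g\|+C_n|g|$ for all $n$, then the essential spectral radius of $\mathcal L$ is at most $\kappa$. This gives the last assertion. ∎

## 4. Proof of the Results of Section 2.1

In Sections 4.1–4.3 we assume HP-1 and HP-2. Comparison with $\mathbf 0$ gives $P_tN\le a(t)N$ and $P_\eta(\eta_t(0)\ne0)\le\delta(t)$.

### 4.1 The Leading Eigenvalue

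Let $F$ be a translation invariant function of finite configurations with $F(\mathbf 0)=0$, and put $\nabla F(\eta,k)=F(\eta^{0,k})-F(\eta)$. Let $\mathcal F$ be the space of those $F$ for which $\nabla F$ extends to an element of $\mathcal B$, with norm $\|F\|=\|\nabla F\|$. Then $|F|\le\|F\|N$, and $\nabla$ identifies $\mathcal F$ with a closed subspace of $\mathcal B$.

The sum in (2.4) telescopes when $g=\nabla F$ and $\varphi=1$, so $\nabla P_tF=\mathcal L_{t,0}\nabla F$. Thus Theorem 2.5 applies to $P_T$ on $\mathcal F$.

**Lemma 4.1.** The spectral radius of $P_T$ on $\mathcal F$ is $\rho$, and there is an eigenvalue of modulus $\rho$.

*Proof.* We have $N\in\mathcal F$. Erase the initial spins outside $B_{8vt}$ and use Lemma 1.1 to get
$$\tfrac12\delta(t)\le\sup_\eta P_\eta(\eta_t(0)\ne0)\le|B_{8vt}|\,\|P_tN\|+2e^{-7vt}.$$
By Lemma 1.2, $\|P_tN\|\ge e^{-\gamma t+o(t)}$, so the spectral radius is at least $\rho$. By (2.6) it is the modulus of an eigenvalue. Since $\|\nabla P_tF\|_\infty\le a(t)\|\nabla F\|_\infty$, no eigenvalue has modulus larger than $\rho$. ∎

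Take $\alpha$ from Lemma 1.3 at time $T$, and define
$$V(\eta)=\sum_{x,y\text{ occupied}}e^{\alpha|x-y|}\ \ge\ N(\eta)\,e^{\alpha\operatorname{diam}(\eta)/2}.\tag{4.1}$$

**Lemma 4.2.** $P_TV\le\kappa V+CN$.

*Proof.* Build $\eta$ from $\mathbf 0$ by inserting its spins at the occupied sites $x_1,\dots,x_n$, one at a time. Let $D_i$ be the damage caused by the $i$-th insertion, and $Y_i$ its weighted size as in Lemma 1.3. Every occupied site of $\eta_T$ lies in some $D_i$, so
$$V(\eta_T)\le\sum_{i,j}e^{\alpha|x_i-x_j|}\,Y_iY_j.$$
In expectation, the pairs with $|x_i-x_j|\ge\ell_0$ contribute at most $2a(T)^2V(\eta)$. There are at most $|B_{\ell_0}|n$ other pairs, and each contributes a bounded amount. ∎

**Proposition 4.3.** There are a QSD $\nu$ with parameter $\gamma$ and $\nu(V)<\infty$, and a function $h\in\mathcal F$, positive on $S$, with $P_th=e^{-\gamma t}h$ and $\nu(h)=1$. For all $F\in\mathcal F$ and $t\ge0$,
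$$|e^{\gamma t}P_tF-\nu(F)h|\le Ce^{-\epsilon t}\|F\|\,N.\tag{4.2}$$

*Proof.* *Construction of $\nu$.* Let $F_*$ be an eigenfunction given by Lemma 4.1, and choose $\eta_*$ with $F_*(\eta_*)\ne0$. For $(n-1)T<t\le nT$,
$$\rho^n|F_*(\eta_*)|\le\|F_*\|\,P_{nT}N(\eta_*)\le CP_tN(\eta_*).$$
For $0<s<\gamma$, define the measure $G_s=\int_0^\infty e^{st}P_t(\eta_*,\cdot)\,dt$ on $S$. Then $G_s(N)<\infty$, and the last display shows that $G_s(N)\to\infty$ as $s\uparrow\gamma$.

By Lemma 1.1, $P_tV(\eta_*)$ is locally bounded in $t$. So $J=\int_0^{t_1}e^{st}P_tV(\eta_*)\,dt$ is finite for each $t_1$, and Lemma 4.2 gives
$$J\le C+(\kappa/\rho)J+CG_s(N).$$
Hence $G_s(V)\le C+CG_s(N)$, uniformly in $s$.

Only finitely many elements of $S$ have diameter below a given bound. By (4.1), the measures $G_s/G_s(N)$ therefore converge in $\ell^1(S)$, along some sequence $s\uparrow\gamma$, to a measure under which $N$ has integral $1$ and $V$ is integrable. The total mass of $e^{st}G_sP_t-G_s$ is bounded in absolute value, uniformly in $s$. So the normalized limit $\nu$ is a QSD with parameter $\gamma$. By irreducibility it charges every point of $S$.

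*Construction of $h$.* We have $P_T|F_*|\ge\rho|F_*|$, and the two sides have the same finite integral under $\nu$. So they are equal. Let $h$ be the multiple of $\int_0^Te^{\gamma t}P_t|F_*|\,dt$ with $\nu(h)=1$. Then $h>0$ on $S$ and $P_th=e^{-\gamma t}h$.

*Convergence.* The transition function $e^{\gamma t}P_t(\eta,\zeta)h(\zeta)/h(\eta)$ on $S$ is irreducible and has the stationary distribution $\nu h$. The ergodic theorem gives $e^{\gamma t}P_t(\eta,\zeta)\to h(\eta)\nu(\zeta)$. Also $e^{\gamma t}P_t(\eta,\zeta)\le\nu(\zeta)/\nu(\eta)$. By dominated convergence,
$$e^{\gamma t}P_tF(\eta)\to\nu(F)h(\eta),\qquad F\in\mathcal F,\ \eta\in S.\tag{4.3}$$

Let $\Pi$ be the spectral projection of $Q=P_T/\rho$ for its eigenvalues of modulus $1$. It has finite rank, and $\|Q^n(I-\Pi)\|\le Ce^{-\epsilon n}$. By (4.3), $Q^n$ converges pointwise on the finite dimensional space $\Pi\mathcal F$, hence in norm. A matrix whose powers converge and whose eigenvalues all have modulus $1$ is the identity. Therefore $\Pi F=\nu(F)h$. In particular $h\in\mathcal F$, and (4.2) holds for $t=nT$. Applying $e^{\gamma s}P_s$ with $s\le T$ gives it for all $t$. ∎

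### 4.2 A Lower Bound for $h$

To turn (4.2) into a relative estimate we need $h\ge cN$. Call $x$ *$(L,L')$-isolated* in $\eta$ if it is occupied and $\eta$ vanishes on $B(x,L')\setminus B(x,L)$.

**Lemma 4.4.** There is $L$ such that for every $L'>L$,
$$\inf_{\eta\in\Omega:\ \eta(0)\ne0}P_\eta\big(0\text{ is }(L,L')\text{-isolated in }\eta_1\big)>0.$$

*Proof.* Let $\ell$ be large, $t=\ell/(2v)$ and $\Lambda=B_{101\ell}\setminus B_\ell$. By Lemmas 1.1 and 1.2, for any $\eta$ there is positive probability that $R_t(x)\le\ell$ and $X_t\eta(x)=0$ for all $x\in B_{100\ell}$. On this event $X_t^\Lambda\eta$ is obtained from $\eta$ by finitely many updates, and has three properties.

- It agrees with $\eta$ on $B_{\ell-r}$.
- It vanishes on $B_{100\ell}\setminus B_{3\ell}$, where it equals $X_t\eta$.
- If $L\le\ell-r$ and $\eta$ vanishes on $B_{4\ell}\setminus B_L$, then it also vanishes on $B_{3\ell}\setminus B_L$.

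For the third property, note that the updates in $\Lambda$ do not read $B_L$. We may therefore erase the spins in $B_L$, and then compare with $\mathbf 0$ using Lemma 1.1.

Apply this once with a large $\ell=\ell_1$ and put $L=3\ell_1$. Then apply it with $\ell=10\ell_1,100\ell_1,\dots$, until $100\ell\ge L'$. For each $\eta$ with $\eta(0)\ne0$, this gives a finite sequence of maps which makes $0$ an $(L,L')$-isolated site. The same sequence works in a neighborhood of $\eta$, so by compactness finitely many sequences suffice. With positive probability, any one of them is exactly the list of updates in $[0,1]$ centered in a fixed large ball. The updates outside that ball do not interfere. ∎

**Proposition 4.5.** $h\ge cN$.

*Proof.* Suppose $\eta$ is split into configurations $\zeta$ and $\zeta'$ with disjoint sets of occupied sites. Telescoping over both sets gives
$$|h(\eta)-h(\zeta)-h(\zeta')|\le\|h\|\sum_{\zeta(x)\ne0}\ \sum_{\zeta'(y)\ne0}w(x-y)^{-1}.$$
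Let $h_0>0$ be the minimum of $h$ over nonempty configurations supported in $B_L$. Choose $L'$ so that
$$\|h\|\,|B_L|\sum_{|y|>L'-L}w(y)^{-1}\le h_0/2.$$

If $x$ is $(L,L')$-isolated, erasing $B(x,L)$ lowers $h$ by at least $h_0/2$. It removes at most $|B_L|$ isolated sites, and the others remain isolated. Since $h\ge0$, repeating this shows that $h$ is at least $h_0/(2|B_L|)$ times the number of isolated sites. Lemma 4.4 now gives $e^{-\gamma}h=P_1h\ge cN$. ∎

### 4.3 Proof of Theorem 2.1 and Corollary 2.2

Part 2 follows from Propositions 4.3 and 4.5.

*Proof of part 3.* Since $h\ge c$, we may assume that $t$ is large. Put $K=2v+6\gamma$ and $\ell=Kt$.

Call an occupied site $z$ a *leader* if it is the smallest occupied site in $B(z,\ell)$. Distinct leaders are more than $\ell$ apart. A leader $z$ has *type $A$* if the restriction of the configuration to $B(z,2\ell)$ belongs to $A$. Let $H$ count the leaders, and let $H_A$ count those of type $A$.

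If $z$ has type $A$ and some site outside $B(z,2\ell)$ is occupied, then the smallest such site is also a leader. Therefore
$$\{\tau>t\}=\{H(\eta_t)\ge1\},\qquad\{\eta_t\in A\}=\{H(\eta_t)=H_A(\eta_t)=1\}.\tag{4.4}$$

*Means.* Both $H$ and $H_A$ are sums of translates of an indicator depending only on $B_{2\ell}$. So their norms in $\mathcal F$ are at most $C\ell^{2d+1}$. Both are at most $N$, and on $\{\operatorname{diam}\le\ell\}$ they equal $1$ and $1_A$ respectively. By (4.1), (4.2) and Proposition 4.5,
$$E_\eta H(\eta_t)=M\big(1+O(e^{-\epsilon t})\big),\qquad E_\eta H_A(\eta_t)=M\big(\nu(A)+O(e^{-\epsilon t})\big).\tag{4.5}$$

*Localization.* Define $\tilde\eta(x)=X_t^{B(x,\ell/2)}\eta(x)$. Its restrictions to two sets more than $\ell$ apart are independent. It vanishes outside the $\ell$-neighborhood $U$ of the occupied sites of $\eta$, and $|U|\le|B_\ell|N(\eta)$.

By Lemma 1.1, the expected number of sites where $\tilde\eta\ne\eta_t$ is at most
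$$|U|\,P(R_t(0)>\ell/2)+N(\eta)\,E\big[|B_{R_t(0)}|;\,R_t(0)>\ell\big]\le Ct^de^{-3\gamma t}N(\eta).$$
Changing one spin changes $H$ and $H_A$ by at most $|B_{2\ell}|$. Hence
$$E|H(\eta_t)-H(\tilde\eta)|+E|H_A(\eta_t)-H_A(\tilde\eta)|\le Ce^{-\gamma t}M.\tag{4.6}$$
Also $P(\tilde\eta(x)\ne0)\le\tilde\delta:=\delta(t)+2e^{-3\gamma t}=e^{-\gamma t+o(t)}$.

*Poisson approximation.* We use the following form of [2, Theorem 2]. Let $(I_i)$ be finitely many indicators, each independent of the family of those outside a neighborhood $\mathcal N_i\ni i$. Put
$$b=\sum_i\sum_{j\in\mathcal N_i}\big(EI_i\,EI_j+1_{\{j\ne i\}}E[I_iI_j]\big).$$
Then $(I_i)$ is within $4b$, in total variation, of independent Poisson variables with the same means.

For each $z\in U$ take two indicators: that $z$ is a leader of $\tilde\eta$ of type $A$, and that it is a leader not of type $A$. Take neighborhoods of radius $5\ell$. Two distinct sites can both be leaders only if they are more than $\ell$ apart, and then they are both occupied with probability at most $\tilde\delta^2$. So
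$$b\le C|U|\,|B_{5\ell}|\,\tilde\delta^2\le Ce^{-\gamma t/2}M.$$
Together with (4.4)–(4.6), this bounds the left side of (2.1) by $Ce^{-\epsilon t}M$. That proves (2.1), with $\epsilon/2$ in place of $\epsilon$, when $M\le e^{\epsilon t/2}$.

If $M>e^{\epsilon t/2}$, use $\operatorname{Var}H(\tilde\eta)\le EH(\tilde\eta)+b\le CM$. Chebyshev's inequality and (4.6) give
$$P_\eta(H(\eta_t)\le1)\le C/M+Ce^{-\gamma t}.$$
By (4.4), this proves (2.1) in the remaining case. ∎

*Proof of parts 1 and 4.* By (2.1), $e^{\gamma t}P_\eta(\tau>t)\to h(\eta)$, so $\lambda_{cr}=\gamma$. The moment bound follows from (4.1).

Let $\mu$ be any law on $S$, and regard $M=e^{-\gamma t}h$ as a function on $S$. Integrate (2.1) and use $1-e^{-M}\asymp M\wedge1$. For each $\zeta\in S$ and large $t$ this gives
$$P_\mu(\eta_t=\zeta\mid\tau>t)=\chi(t)\,\nu(\zeta)+O(e^{-\epsilon t}),\qquad\chi(t)=\frac{\mu(Me^{-M})}{\mu(1-e^{-M})}.$$
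If $\mu$ is a QSD, the left side is $\mu(\zeta)$. Then $\mu$ is proportional to $\nu$, so $\mu=\nu$.

In general, $\mu$ is attracted to $\nu$ exactly when $\chi(t)\to1$. Since $1-e^{-M}-Me^{-M}\asymp(M\wedge1)^2$, this means
$$\mu\big((M\wedge1)^2\big)=o\big(\mu(M\wedge1)\big).$$
As $M\asymp N/n$ with $n=e^{\gamma t}$, this is (2.2). When $\mu(N)<\infty$, (2.2) holds by dominated convergence. ∎

*Proof of Corollary 2.2.* For fixed $\eta$, both $M$ and $\nu(\operatorname{diam}>Kt)$ are exponentially small, so the first two claims follow from (2.1). For the last claim, take $t=(s+\log h(\eta))/\gamma$. Then $M=e^{-s}$, and $t\to\infty$ by Proposition 4.5. ∎

### 4.4 Proof of Proposition 2.3

Fix $u_0>0$. For $u\in[0,u_0]$ let $f(t)=f_u(t)=P_{\mathbf 1}(\eta_t(0)=1)$, which is nonincreasing in $t$ and in $u$. Use the same $q$ for all these systems. Write $\sigma_x(\eta)=\eta(x)$ and $\partial_zg(\eta)=g(\eta^{z,1})-g(\eta^{z,0})$. By Lemma 1.1 all functions below have summable oscillations, which justifies the generator computations [14, Chapter I].

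Fix $t$. Duhamel's formula gives
$$-\frac{\partial f(t)}{\partial u}=\int_0^tI(s)\,ds,\qquad I(s)=E_{\mathbf 1}\sum_z\eta_s(z)\,\partial_zP_{t-s}\sigma_0(\eta_s).$$
Define $J(s)$ in the same way as $I(s)$, with the factor $\eta_s(z)$ replaced by the flip rate at $z$. The upward part of $J(s)$ minus its downward part equals $f'(t)\le0$. Hence $J(s)\le2qI(s)$.

Fix $s_0\le s\le t$. Start $\eta$ from $\mathbf 1$ at time $0$, and a second process $\xi$ from $\mathbf 1$ at time $s_0$. Let them use independent updates until time $s$ and common updates afterwards. Put $\Phi(s)=E[\xi_t(0)\eta_t(0)]$. Then $\Phi(s_0)=f(t)$ and $\Phi(t)=f(t)f(t-s_0)$. Subtracting the generators of the two couplings gives
$$-\Phi'(s)=E\sum_mq_m\big(X(m\xi_s)(0)-X\xi_s(0)\big)\big(X(m\eta_s)(0)-X\eta_s(0)\big).$$
Here $m$ runs over all translates of the maps, $q_m$ is the rate of $m$, and $X$ is an independent copy of $X_{t-s}$.

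The first factor vanishes unless $m\xi_s\ne\xi_s$. That event is independent of $(\eta_s,X)$ and has probability at most $|B_r|f(s-s_0)$. Thus $-\Phi'(s)\le|B_r|f(s-s_0)J(s)$. Integrating over $s\in[s_0,t]$ and then over $s_0\in[0,t]$ yields
$$f(t)\int_0^t(1-f)\ \le\ C\Big(\int_0^tf\Big)\Big(-\frac{\partial f(t)}{\partial u}\Big).$$
Since $f_0(t)\to0$, the state $\mathbf 1$ is not absorbing, so $f_u(\frac12)\le f_0(\frac12)<1$. For integers $n\ge1$ we obtain
$$-\frac{\partial f(n)}{\partial u}\ge c_1\frac{n}{\sum_{k<n}f(k)}\,f(n).$$

Lemma 3.1 of [8] states the following. Let $g_n$ be a convergent, uniformly bounded sequence of nonnegative increasing differentiable functions on $[0,\beta_0]$, with $g_n'\ge ng_n/\sum_{k<n}g_k$. Then there is $\beta_1\in[0,\beta_0]$ such that $g_n(\beta)$ decays exponentially for $\beta<\beta_1$, and $\lim g_n(\beta)\ge\beta-\beta_1$ for $\beta>\beta_1$.

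Apply this to $g_n(\beta)=f_{u_0-\beta/c_1}(n)$ with $\beta_0=c_1u_0$. The limit vanishes identically, so $\beta_1=\beta_0$. Hence $f_{u_0}$ decays exponentially, which is HP-1. ∎

## 5. Proof of the Results of Section 2.2

Assume HP-1 and HP-3. Identify $\Omega_0=\{\eta:\eta(0)=0\}$ with $\{(\eta,1)\}\subset\mathcal E$. The flow preserves order, so $\mathcal L_t^\varphi$ acts on functions on $\Omega_0$, and Theorem 2.5 holds on the corresponding space $\mathcal B_0$. With $\sigma_x$ and $\partial_0$ as in Section 4.4,
$$\mathcal L_{t,p}1=\sum_xe^{ip\cdot x}\,\partial_0P_t\sigma_x,\qquad\mathcal L_{s,p}\mathcal L_{t,p}1=\mathcal L_{s+t,p}1.\tag{5.1}$$
The second identity follows from the first by translation invariance and telescoping. Note also that $\|\mathcal L_{t,0}1\|_\infty=a(t)$.

Put $L_p=\mathcal L_{T,p}$. It has a nonnegative kernel on $\mathbb Z^d\times\Omega_0$:
$$L_pg(\eta)=\int e^{ip\cdot x}g(\zeta)\,L(\eta;dx,d\zeta).$$
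Apply (2.5) to $\varphi=e^{\alpha|x|}1_{\{x\}}$. It shows that the coefficient of $e^{ip\cdot x}$ in $L_p$ has norm at most $Ce^{-\alpha|x|}$. So $p\mapsto L_p$ is analytic, and we can follow the spectral method of Nagaev and Guivarc'h [12].

### 5.1 The Peripheral Spectrum

**Lemma 5.1.** For every $\eta\in\Omega_0$, the support of $L(\eta;\cdot)$ contains $\{0\}\times\Omega_0$. If $c_+(\mathbf 0^{e_j,1})>c_+(\mathbf 0)$, it also contains $\{-e_j\}\times\Omega_0$.

*Proof.* Any prescribed finite list of updates in a large ball occurs with positive probability. Maps which set a spin to a constant can write any pattern around the origin while the origin remains the only damaged site. This proves the first claim.

For the second, first set all spins in $B_{2r}\setminus\{0\}$ to $0$. By the assumption on $c_+$, some update at $-e_j$ then damages that site. Finally, write the desired pattern at all other sites of a large ball around $-e_j$. ∎

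**Proposition 5.2.** The number $\rho$ is an algebraically simple eigenvalue of $L_0$, with a strictly positive eigenfunction $h$. The rest of the spectrum lies in a smaller disc. Under the assumption on $c_+$ in Theorem 2.4(2), the spectral radius of $L_p$ is less than $\rho$ for all $p\in[-\pi,\pi]^d\setminus\{0\}$.

*Proof.* We have $\|L_p^ng\|_\infty\le a(nT)\|g\|_\infty$, with equality for $p=0$ and $g=1$. By (2.6), every $L_p$ has spectral radius at most $\rho$, and $L_0$ has an eigenfunction $g_*$ whose eigenvalue has modulus $\rho$.

Choose $\eta_*$ with $g_*(\eta_*)\ne0$. The measures $\sum_ns^{-n}L_0^n(\eta_*,\cdot)$ are finite for $s>\rho$, and their masses diverge as $s\downarrow\rho$. After normalization, a weak limit point is a probability measure $\omega$ on $\Omega_0$ with $\omega L_0=\rho\omega$. By Lemma 5.1 it has full support.

Integrating $L_0|g_*|\ge\rho|g_*|$ against $\omega$ shows that equality holds everywhere. So $h=|g_*|/\omega(|g_*|)$ is an eigenfunction, and it is strictly positive by Lemma 5.1. It follows that the powers of $L_0/\rho$ are bounded in sup norm. This excludes a Jordan block at $\rho$.

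Let $(\eta,x,\zeta)$ have the law $\rho^{-1}\omega(d\eta)L(\eta;dx,d\zeta)h(\zeta)$. Both $\eta$ and $\zeta$ then have law $h\omega$. Suppose that $L_pg=z\rho g$ with $g\ne0$, and put $u=g/h$. Then $E[e^{ip\cdot x}u(\zeta)\mid\eta]=zu(\eta)$, so
$$E\big|e^{ip\cdot x}u(\zeta)-zu(\eta)\big|^2=(1-|z|^2)\,E|u(\eta)|^2.\tag{5.2}$$

If $|z|=1$, continuity gives $e^{ip\cdot x}u(\zeta)=zu(\eta)$ on the support of the law. This support contains $\Omega_0\times\{0\}\times\Omega_0$, so $u$ is constant and $z=1$. This proves the claims for $p=0$. Under the additional assumption we may also take $x=-e_j$, which forces $p=0$. ∎

### 5.2 Proof of Theorem 2.4

By analytic perturbation of a simple isolated eigenvalue, for $p$ near $0$,
$$L_p^n=\rho(p)^n\big(\Pi_p+O(e^{-\epsilon n})\big).$$
Here $\rho(p)$ and the rank one projection $\Pi_p$ are analytic, and $\Pi_0g=\omega(g)h$. Put $h_p=\Pi_p1$. By (5.1),
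$$\mathcal L_{s,p}h_p=\lim_n\rho(p)^{-n}\mathcal L_{s+nT,p}1=\Pi_p\mathcal L_{s,p}1=\phi_p(s)h_p$$
for some scalar $\phi_p(s)$. The same identities give $\phi_p(s+s')=\phi_p(s)\phi_p(s')$ and $\phi_p(T)=\rho(p)$.

The flow is almost surely continuous at each fixed time, so dominated convergence shows that $\phi_p(s)$ is jointly continuous. Hence $\phi_p(s)=e^{-\gamma(p)s}$ with $\gamma(p)$ analytic. Since $\phi_0>0$, we have $\gamma(0)=\gamma$. Writing $t=s+nT$ with $s<T$, we conclude that
$$\mathcal L_{t,p}1=e^{-\gamma(p)t}\big(h_p+O(e^{-\epsilon t})\big)\tag{5.3}$$
in sup norm, uniformly in $p$ in a neighborhood $\mathcal U$ of $0$.

*Proof of part 1.* Let $\xi^x$ equal $1$ exactly at the sites smaller than $x$. Almost surely $X_t\eta(0)$ depends on finitely many spins of $\eta$, so telescoping gives
$$X_t\mathbf 1(0)-X_t\mathbf 0(0)=\sum_x\Big(X_t(\xi^x)^{x,1}(0)-X_t\xi^x(0)\Big).$$
Take expectations and translate each term by $-x$. The right side becomes $\mathcal L_{t,0}1(\xi^0)$. Now (5.3) gives the claim with $A_0=h(\xi^0)>0$. ∎

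*Proof of part 2.* Reversibility and detailed balance at the origin give
$$-\frac{\partial}{\partial t}\Gamma(t,x)=\int_{\Omega_0}c_+\,\partial_0P_t\sigma_x\,d\varpi.$$
Since $\Gamma(t,x)\to0$ as $t\to\infty$, (5.1) yields
$$\hat\Gamma(t,p)=\int_t^\infty\int_{\Omega_0}c_+\,\mathcal L_{s,p}1\,d\varpi\,ds.\tag{5.4}$$
After shrinking $\mathcal U$, (5.3) gives the stated expansion on $\mathcal U$, with
$$Z(p)=\gamma(p)^{-1}\int_{\Omega_0}c_+h_p\,d\varpi,\qquad Z(0)>0.$$
Reversibility and translation invariance give $\Gamma(t,x)=\Gamma(t,-x)$. So $\hat\Gamma$ is real and even in $p$, and the expansion shows that $\gamma(p)$ and $Z(p)$ are real and even as well.

Let $\Sigma$ be the Hessian of $\gamma(p)$ at $0$, and fix $y\in\mathbb R^d$. Apply (5.2) with $p=sy$, $u=h_p/h$ and $z=e^{-(\gamma(p)-\gamma)T}$. The variable $x$ has an exponential moment, so we may compare the terms of order $s^2$. This gives
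$$T\,y\cdot\Sigma y=E\big|iy\cdot x+\dot u(\zeta)-\dot u(\eta)\big|^2,$$
where $\dot u$ is the derivative of $h_{sy}/h$ at $s=0$, a continuous function. If this quantity is zero, the integrand vanishes at the points $(\eta,-e_j,\eta)$ of the support, and so $y=0$. Thus $\Sigma$ is positive definite. Shrink $\mathcal U$ so that $Z(p)>0$ and $\gamma(p)\ge\gamma+c|p|^2$ on it.

For each $p\notin\mathcal U$, Proposition 5.2 gives an $n$ with $\|L_p^n\|<\rho^n$, and this inequality persists near $p$. By compactness, $\|L_p^n\|\le Ce^{-\epsilon n}\rho^n$ uniformly outside $\mathcal U$. With (5.1) and (5.4), this gives the bound for $p\notin\mathcal U$.

Finally, (2.3) follows by Fourier inversion, the substitution $p=y/\sqrt t$, and dominated convergence. ∎

## 6. Examples

### 6.1 Contact Processes with Nonlinear Infection

Let $n(\eta)$ be the number of occupied nearest neighbors of the origin. Take $c_+=g(n)$, where $g(0)=0$ and $g(k)>0$ for $k\ge1$, and take $c_-=u>0$. Births and deaths lead from any nonempty finite set to any other, so HP-2 holds.

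If $g$ is nondecreasing, let $u_c$ be the infimum of the death rates for which the point mass at $\mathbf 0$ is the only invariant law. By Proposition 2.3, Theorem 2.1 applies for every $u>u_c$. This includes cooperative rates such as $g(k)=k+k^2$, for which the process is not additive. HP-1 fails for $u<u_c$, and we make no claim at $u_c$.

Monotonicity of $g$ is not needed when $g(k)\le\lambda k$ and $u$ is above the threshold for the linear rate $\lambda k$. The process is then dominated by a subcritical contact process, so HP-1 holds and Theorem 2.1 applies again.

### 6.2 The Stochastic Ising Model

Consider the heat bath dynamics of the nearest neighbor Ising ferromagnet at zero field and inverse temperature $0<\beta<\beta_c(d)$. It is reversible, satisfies HP-3, and has $c_+$ strictly increasing in each neighboring spin. Martinelli and Olivieri [16] proved that at every such temperature it converges to equilibrium exponentially fast in the uniform norm, which is HP-1. So both parts of Theorem 2.4 apply.

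Thus, with $\gamma$ the spectral gap, the magnetization from the all-plus state is asymptotic to a constant times $e^{-\gamma t}$. The equilibrium autocorrelation of a spin is asymptotic to a constant times $t^{-d/2}e^{-\gamma t}$.

On the torus $(\mathbb Z/n\mathbb Z)^d$, Lubetzky and Sly [15] proved that for $\beta<\beta_c$ the mixing time, at any fixed accuracy, is within $O(1)$ of the time at which the magnetization per site falls to $n^{-d/2}$. By Lemma 1.1, the magnetizations on the torus and on $\mathbb Z^d$ differ by $O(e^{vt-n/4})$. Theorem 2.4(1) therefore locates the mixing time up to a bounded error:
$$t_{\rm mix}=\frac{d}{2\gamma}\log n+O(1).$$
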